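\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathrm G}\newcommand{\rI}{\mathrm I}\newcommand{\rH}{\mathrm H}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\bL}{\boldsymbol\Lambda}\newcommand{\bT}{\mathbf T}\newcommand{\bS}{\mathbf S}
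\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}\newcommand{\gc}{\mathfrak c}
\newcommand{\gl}{\mathfrak l}\newcommand{\gm}{\mathfrak m}\newcommand{\gn}{\mathfrak n}
\newcommand{\go}{\mathfrak o}\newcommand{\gp}{\mathfrak p}\newcommand{\gq}{\mathfrak q}
\newcommand{\gP}{\mathfrak P}
\newcommand{\sa}{\mathsf a}\newcommand{\sd}{\mathsf d}\newcommand{\sx}{\mathsf x}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Weight $1$ Eisenstein points of Hilbert eigenvarieties]{Singularities of Hilbert eigenvarieties at weight $1$ Eisenstein points}
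\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cuspidal Hilbert eigenvariety of a totally real field of degree $d\geqslant2$ at a weight $1$ Eisenstein point with any number of irregular primes above $p$. Assuming only that the Eisenstein character is non-trivial over $F(\mu_{p^\infty})$, we prove an $R=T$ theorem, show that the local ring is Cohen--Macaulay and decide exactly when it is Gorenstein. With two or more irregular primes it never is, apart from one configuration over quartic fields. These results do not use Leopoldt's conjecture or the non-vanishing of Gross' regulator. When $p$ splits completely in the field cut out by the character, we also show that the weight map has local degree at least $2\binom{2d-2}{d-1}$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a totally real field $F$ of degree $d\geqslant2$. Let $\phi$ be a totally odd character of finite order of $\G_F$, let $\gn$ be the prime-to-$p$ part of its conductor and let $H$ be the CM field which it cuts out. Write $\cE$ for the nearly ordinary locus of the reduced cuspidal Hilbert eigenvariety of tame level $\gn$ (see \S\ref{s:hida}). It is finite over a weight space of dimension $d+1$.

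A $p$-stabilisation $f$ of the weight $1$ Eisenstein series $E_1(\mathbf1,\phi)$ amounts to the choice of a constituent $\theta_v$ of $(\mathbf1\oplus\phi)_{|\G_v}$ for each $v\mid p$. It divides the set $\Sigma_p$ of primes above $p$ into three parts:
\[
\Sigma_0=\{v:\phi_{|\G_v}=\mathbf1\},\quad
\Sigma_1=\{v\notin\Sigma_0:\theta_v=\mathbf1\},\quad
\Sigma_\phi=\{v\notin\Sigma_0:\theta_v=\phi_{|\G_v}\}.
\]
The primes in $\Sigma_0$ are called \emph{irregular}. Put $d_v=[F_v:\Q_p]$, let $d_0,d_1,d_\phi$ be the sums of the $d_v$ over the three parts, and set
\[
r=\#\Sigma_0,\qquad e=\max(d_1,d_\phi).
\]
Throughout, $f$ is a stabilisation which lies on $\cE$. By \cite[\S3]{DKV} this is the case when $\Sigma_\phi=\varnothing$ and $r\geqslant1$. At such a point $\cE$ meets an Eisenstein family, and the Deligne--Ribet $p$-adic $L$-function has a trivial zero of order at least $r$. Let $\cT$ be the completed local ring of $\cE$ at $f$, and $\varLambda=k[[X,X_1,\dots,X_d]]$ that of the weight space, where $k$ is a finite extension of $\Q_p$ and $X$ is the parallel weight variable. Put $\cT_\cusp=\cT/(X_1,\dots,X_d)$.

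Over $\Q$, Betina, Dimitrov and Pozzi \cite{BDP} showed that the cuspidal eigencurve is \'etale over the weight space at $f$, and that the Gorenstein property is lost once the two Eisenstein components are added. Betina, Dimitrov and Shih \cite[Theorem~A]{BDS} treated totally real fields when $p$ is odd, $\Sigma_\phi=\varnothing$, $r=1$ and Leopoldt's conjecture holds. They proved that $\cE$ is smooth at $f$ if $d_0\in\{1,d-1,d\}$, and that otherwise none of its components is factorial at $f$. For $r\geqslant2$ they deduced from \cite{DKV} that the cuspidal eigencurve is singular and that the weight map is ramified. To our knowledge no finer description was available in that case. Related results over $\Q$ are those of \cite{BMP}, on irregular cusp forms, and of \cite{Mak}, on integral Hecke algebras.

We allow all $p$, all $r$ and all stabilisations, and we replace Leopoldt's conjecture by the condition
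\begin{equation}\tag{TW}\label{TW}
H\not\subset F(\mu_{p^\infty}).
\end{equation}
It holds if $\gn\neq1$. It also holds if $\phi$ is unramified at some $v\mid p$ of odd absolute ramification index, because the inertia group at $v$ in $\Gal(F(\mu_{p^\infty})/F)$ then contains complex conjugation. In particular \eqref{TW} is automatic if $r\geqslant1$ and $p$ is unramified in $F$.

\begin{theoremletter}\label{A}
Assume \eqref{TW}.
\begin{enumerate}
\item The ring $\cT$ is Cohen--Macaulay. The ring $\cT_\cusp$ is reduced, and is thus the completed local ring at $f$ of the cuspidal eigencurve of parallel weight.
\item The rings $\cT$ and $\cT_\cusp$ are Gorenstein if and only if one of the following holds:
\begin{itemize}
\item[(a)] $e=d-1$;
\item[(b)] $r=1$ and $e\leqslant1$;
\item[(c)] $e=d/2$, and $d_v\geqslant d/2-1$ for all $v\in\Sigma_0$.
\end{itemize}
In cases {\rm(a)} and {\rm(b)} they are complete intersections.
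\item Their Cohen--Macaulay type is at least the coefficient of $z^{d_1-d_\phi}$ in the product $\prod_{v\in\Sigma_0}(z^{-d_v}+z^{1-d_v}+\dots+z^{d_v})$.
\end{enumerate}
\end{theoremletter}

Thus for $r\geqslant2$ the \emph{cuspidal} eigenvariety fails to be Gorenstein at $f$, with the single exception $(d,e)=(4,2)$. For $r=1$ and $\Sigma_\phi=\varnothing$ it is Gorenstein exactly when $d_0\in\{1,d/2,d-1,d\}$. The Cohen--Macaulay property is of the kind supplied by Hida's control theorems \cite{HidaPAF} for unramified $p\geqslant5$; the main assertions are (ii) and (iii).

The theorem comes with a Galois theoretic description of $\cT$. In \S\ref{s:pseudo} we define a universal nearly ordinary pseudo-deformation ring $\cR$, with ideal of reducibility $I$. Let $\nu\in\{0,1,2\}$ be the number of empty sets among $\Sigma_1$ and $\Sigma_\phi$.

\begin{theoremletter}\label{B}
Assume \eqref{TW}.
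\begin{enumerate}
\item One has $\cR/\Ann(I)\xrightarrow{\sim}\cT$, and $\Ann(I)$ is generated by $\nu$ determinants of size $r$.
\item If $\Sigma_\phi=\varnothing$, then $\cR^{\ord}=\cR/(X_1,\dots,X_d)$ is the completed local ring at $f$ of the full reduced eigencurve of parallel weight. It is Cohen--Macaulay, and it is not Gorenstein if $\Sigma_0=\Sigma_p$.
\end{enumerate}
\end{theoremletter}

Suppose next that $p$ splits completely in $H$, as it does in \cite{BDP}. There are $d\times d$ matrices $L^\pm$ such that the restrictions at $p$ of the classes in $\rH^1(F,\phi^{\pm1})$ are the tuples $(b_v\log_p+(L^\pm b)_v\ord_p)_v$ with $b\in k^d$. Their determinants are Gross' regulators, up to sign.

\begin{theoremletter}\label{C}
If $p$ splits completely in $H$, then $\rk_\varLambda\cT\geqslant2\binom{2d-2}{d-1}$. Equality holds if Leopoldt's conjecture is true for $(F,p)$ and the equations
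\begin{equation}\label{system}
b_vc_v=b_wc_w,\qquad b_v(L^-c)_v+c_v(L^+b)_v=0\qquad(v,w\mid p)
\end{equation}
have no solution $(b,c)\in(\PP^{d-1}\times\PP^{d-1})(\bar\Q_p)$.
\end{theoremletter}

The last condition generalises the non-vanishing of the sum of the $\mathcal L$-invariants of $\phi$ and $\phi^{-1}$, which is responsible for \'etaleness over $\Q$. It holds for generic matrices (Remark~\ref{generic}). Our last result identifies the singularities found in \cite{BDS}, and does not require \eqref{TW}.

\begin{theoremletter}\label{D}
Assume that $r=1$, that $\Sigma_\phi=\varnothing\neq\Sigma_1$, and that Leopoldt's conjecture is true for $(F,p)$. Then $\cT$ is isomorphic to the quotient of $k[[X,Y,Z_{ij}]]$ by the $2\times2$ minors of the $d_1\times d_0$ matrix of variables $(Z_{ij})$.
\end{theoremletter}

The tangent cone of $\cE$ at $f$ depends on polynomials in $p$-adic logarithms, such as the resultant of \eqref{system}, and it may be reducible. We therefore pass to a larger ring $\cT_\infty$, of which $\cT$ is a quotient by a regular sequence. It is obtained by Taylor--Wiles patching \cite{TW} at the reducible characteristic zero point $f$. The auxiliary primes turn the diagonal entries of the local representations at $p$ into free variables. As a result, a weighted tangent cone of $\cT_\infty$ is contained in an explicit torus quotient of a determinantal variety. The Baker--Brumer theorem suffices to show that this quotient is integral once $\nu$ Eisenstein components are removed, and a comparison of dimensions then identifies it with the tangent cone. Theorem~\ref{A} is read off from its canonical module. Hypothesis \eqref{TW} serves only to find the auxiliary primes; we have not been able to remove it.

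Several of the tools are borrowed. Patching at a one-dimensional prime goes back to Skinner and Wiles \cite{SW}. We follow the characteristic zero versions of Pan \cite{Pan} and Newton--Thorne \cite{NT}, which concern irreducible points and use ultrafilters as in \cite{Sch}. Our admissible cocycles are a form of Sweeting's patched cohomology \cite{Swe}. The ordinary condition is that of Calegari and Specter \cite{CS}, and the use of vector bundles on $\PP^1$ to study it is due to Snowden \cite{Sno}. The determinants of Theorem~\ref{B} are modelled on those of \cite{DKV}; see also \cite{DKSW}.

\section{Nearly ordinary pseudo-deformations}

Let $k$ be a finite extension of $\Q_p$ containing the values of $\phi$, and let $\cO$ and $\go$ be the rings of integers of $k$ and $F$. Choose a prime $\gl_0\nmid\gn p$ with $\phi(\gl_0)\ne1$, whose residue characteristic does not divide the order of any root of unity in a quadratic extension of $F$. Let $S$ be the set of places dividing $\gn p\gl_0\infty$, and $\G_S$ the Galois group of the maximal extension of $F$ unramified outside $S$. Fix a complex conjugation $\tau$, and decomposition and inertia groups $\G_v\supset\rI_v$. The reciprocity maps send uniformisers to arithmetic Frobenius elements, and $\varepsilon$ is the cyclotomic character.

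Let $F_\infty$ be the cyclotomic $\Z_p$-extension of $F$, and put
\[
\bL=\cO[[\Gal(F_\infty/F)\times\textstyle\prod_{v\mid p}\go_v^\times/\text{torsion}]]=\cO[[X,X_1,\dots,X_d]].
\]
Multiplying $\phi$ and $\theta_v$ by the tautological characters gives $\Phi:\G_S\to\bL^\times$ and $\Theta_v:\rI_v\to\bL^\times$. The ring $\varLambda$ is the completed localisation of $\bL$ at its augmentation ideal.

\subsection{Two Selmer groups}
The units of $H$ have no $\phi^{\pm1}$-component, so class field theory gives isomorphisms
\begin{equation}\label{cft}
\rH^1(\G_S,\phi^{\pm1})\xrightarrow{\sim}\bigoplus_{v\mid p}\rH^1(\G_v,\phi^{\pm1})/\rH^1_{\rm ur}(\G_v,\phi^{\pm1}).
\end{equation}
The summand at $v$ has dimension $d_v$, and $\rH^1_{\rm ur}$ vanishes unless $v\in\Sigma_0$. Let $B\subset\rH^1(\G_S,\phi)$ be the space of classes trivial at $\Sigma_\phi$, and $C\subset\rH^1(\G_S,\phi^{-1})$ the space of classes trivial at $\Sigma_1$. Their dimensions are
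\[
\beta=d_0+d_1,\qquad\gamma=d_0+d_\phi.
\]
We identify each class with its unique representative vanishing at $\tau$. The space $V_v=\Hom(\G_v,k)$ has dimension $d_v+1$. For $v\in\Sigma_0$ we write $b_v,c_v\in V_v$ for the restrictions of $b\in B$ and $c\in C$.

\subsection{Auxiliary primes}\label{s:primes}
Assume \eqref{TW}, and let $s=d-1+\#\Sigma_p$ be the rank of $\go[1/p]^\times$. The Kummer map
\[
\G_{F(\mu_{p^\infty})}\to\Hom(\go[1/p]^\times,\Z_p(1))
\]
has open image, since $\rH^1(\Gal(F(\mu_{p^\infty})/F),\Q_p(1))=0$. A group is generated by the complement of any proper subgroup. Hence there are $\sigma_1,\dots,\sigma_s\in\G_{F(\mu_{p^\infty})}$ with $\phi(\sigma_j)\neq1$ whose images span a sublattice of finite index.

By Chebotarev's theorem we can choose, for each $n\geqslant1$, a set $Q_n$ of $s$ primes $\gq_{j,n}\notin S$ with Frobenius elements $\sigma_{j,n}$, such that $\sigma_{j,n}$ agrees with $\sigma_j$ on the field generated over $H$ by all $p^n$-th roots of $p$-units of $F$, and $\sigma_{j,n}\to\sigma_j$ in $\G_S$. Then $\mathrm N\gq_{j,n}\equiv1\pmod{p^n}$, and the image of $\go[1/p]^\times$ in
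\[
\Pi_n=\prod_j(\go/\gq_{j,n})^\times\otimes\Z/p^n\simeq(\Z/p^n)^s
\]
has index bounded independently of $n$. If \eqref{TW} fails we put $s=0$ and $Q_n=\varnothing$. Everything in \S\S1--3 is valid in both cases.

Fix a non-principal ultrafilter on the positive integers, to which the words ``almost all'' and all limits over $n$ will refer. Let $\Gamma=\prod_n\G_{S\cup Q_n}$. There is a surjective homomorphism $\lim:\Gamma\to\G_S$, through which we pull back functions, and $\tau$ and the $\G_v$ map diagonally to $\Gamma$.

Call a bounded function $h:\Gamma\to k$ \emph{admissible} if for each $m$ there are locally constant functions $h_n:\G_{S\cup Q_n}\to k/p^m\cO$ such that, for each $g=(g_n)$, one has $h(g)\equiv h_n(g_n)$ for almost all $n$. Such functions form a $k$-algebra containing the continuous functions on $\G_S$. The definition extends to functions with values in a finite dimensional space.

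\begin{lemma}\label{adm}
\begin{enumerate}
\item An admissible cocycle $\Gamma\to k(\phi^{\pm1})$ comes from a continuous cocycle of $\G_S$.
\item An admissible homomorphism $\Gamma\to k$ is continuous on each $\G_v$, $v\mid p$. It is zero if it vanishes on all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the function $h$ in question is $\cO$-valued. Fix $m$. Almost all $h_n$ are $\cO/p^m$-valued cocycles, for otherwise a sequence of counterexamples would give a counterexample for $h$. Below, $N,N',N''$ are non-zero integers independent of $m$ and $n$.

(i) The action of Frobenius on tame inertia shows that the restriction of $h_n$ to inertia at $\gq_{j,n}$ is killed by $\phi^{\pm1}(\sigma_j)-\mathrm N\gq_{j,n}$. For $n\geqslant m$ this factor is $\phi^{\pm1}(\sigma_j)-1$. So some $Nh_n$ is a cocycle of $\G_S$. There are only finitely many such cocycles modulo $p^m$, so almost all $Nh_n$ coincide. Now let $m$ vary.

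(ii) Since $\Hom(\G_v,\cO/p^m)$ is finite, $h\equiv h_n$ on $\G_v$ for almost all $n$. This gives continuity. Suppose that $h$ vanishes on every $\G_v$, and view $h_n$ as a character of the id\`ele class group. Some $Nh_n$ is trivial at $p\infty$ and unramified outside $Q_n$. By reciprocity it is trivial on the image of $\go[1/p]^\times$ in $\Pi_n$. So some $N'h_n$ is everywhere unramified, and some $N''h_n$ is zero. Thus $N''h\equiv0\pmod{p^m}$ for all $m$.
\end{proof}

\subsection{The universal rings}\label{s:pseudo}
Let $T$ be a complete Noetherian local $\varLambda$-algebra with maximal ideal $\gm$ and residue field $k$. Continuity and admissibility of $T$-valued functions are understood modulo each power of $\gm$.

\begin{defn}
A \emph{pseudo-deformation} of $f$ to $T$ on $\G_S$ (resp.\ on $\Gamma$) consists of functions $\sa(g),\sd(g),\sx(g,h)$, continuous (resp.\ admissible) in each variable, and of continuous characters $\chi_v:\G_v\to T^\times$ for $v\mid p$. They are subject to the following conditions.
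\begin{enumerate}
\item They lift $\phi,\mathbf1,0,\theta_v$ respectively, and $\chi_{v|\rI_v}=\Theta_v$.
\item $(\sa,\sd,\sx)$ is a pseudo-representation in the sense of Wiles \cite{Wiles} with determinant $\Phi$. That is, $\sa(1)=\sd(1)=\sd(\tau)=-\sa(\tau)=1$, the function $\sx$ vanishes when one argument is $1$ or $\tau$, one has $\sa(g)\sd(g)-\sx(g,g)=\Phi(g)$, and
\begin{gather}
\sa(gh)=\sa(g)\sa(h)+\sx(g,h),\qquad\sd(gh)=\sd(g)\sd(h)+\sx(h,g),\notag\\
\sx(gg',h)=\sa(g)\sx(g',h)+\sd(g')\sx(g,h),\notag\\
\sx(g,hh')=\sa(h')\sx(g,h)+\sd(h)\sx(g,h'),\notag\\
\sx(g,h)\sx(g',h')=\sx(g,h')\sx(g',h).\label{segre}
\end{gather}
\item With $\alpha_v=\sa-\chi_v$ and $\delta_v=\sd-\chi_v$, one has for all $h,h'\in\G_v$ and all $g$
\begin{equation}\label{ord}
\begin{gathered}
\sx(h,h')=\delta_v(h)\alpha_v(h'),\\
\alpha_v(h)\sx(g,h')=\alpha_v(h')\sx(g,h),\qquad
\delta_v(h)\sx(h',g)=\delta_v(h')\sx(h,g).
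\end{gathered}
\end{equation}
\end{enumerate}
The \emph{ideal of reducibility} $I\subset T$ is generated by the values of $\sx$. We call $T$ \emph{generated} if the values of $\sa,\sd,\sx,\chi_v$ generate it topologically as a $k$-algebra.
\end{defn}

A representation $\rho=\left(\begin{smallmatrix}\sa&\mathsf b\\\mathsf c&\sd\end{smallmatrix}\right)$ over a field, with determinant $\Phi$ and $\rho(\tau)=\mathrm{diag}(-1,1)$, satisfies (ii) with $\sx(g,h)=\mathsf b(g)\mathsf c(h)$. If $\chi_v$ is a quotient of $\rho_{|\G_v}$, then the columns of all the matrices $\rho(h)-\chi_v(h)$ lie on one line, which gives \eqref{ord}.

Put $\xi=\phi^{-1}\sa-\sd$. For $v\in\Sigma_0$ one has $\xi_{|\G_v}=\alpha_v-\delta_v$.

\begin{lemma}\label{first}
Consider a pseudo-deformation to $T$ on $\Gamma$.
\begin{enumerate}
\item The function $\phi^{-1}(h)\sx(g,h)\bmod\gm I$ belongs to $B\otimes C\otimes I/\gm I$.
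\item If $T$ is generated, then $\gm/(\gm^2+I)$ is spanned by $X$, the values of $\alpha_v,\delta_v$ for $v\in\Sigma_0$, and the values of $\xi_{|\G_v}$ for $v\in\Sigma_p\setminus\Sigma_0$. These functions are continuous homomorphisms $\G_v\to\gm/(\gm^2+I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function is a cocycle for $\phi$ in $g$ and for $\phi^{-1}$ in $h$. It is admissible by the Artin--Rees lemma, so Lemma~\ref{adm}(i) applies. For $v\in\Sigma_1$, choose $h'\in\G_v$ with $\phi(h')\neq1$. Then $\alpha_v(h')$ is a unit, and \eqref{ord} shows that $\sx(g,\cdot)\bmod\gm I$ is a multiple of $\phi-1$ on $\G_v$. So its class is trivial at $v$. The case $v\in\Sigma_\phi$ is symmetric.

(ii) The same choice of $h'$ shows that $\chi_v\equiv\sd\pmod I$ for $v\in\Sigma_1$. Likewise $\chi_v\equiv\sa\pmod I$ for $v\in\Sigma_\phi$. Modulo $\gm^2+I$, the functions $\phi^{-1}\sa-1$ and $\sd-1$ are homomorphisms, their sum takes values in $kX$, and their difference is $\xi$. By Lemma~\ref{adm}(ii), the span of $\xi(\Gamma)$ equals that of the $\xi(\G_v)$.
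\end{proof}

The generated Artinian pseudo-deformations on $\Gamma$ form a filtered inverse system with surjective transition maps, since any two are dominated by a subring of their fibre product over $k$. Their embedding dimensions are bounded by Lemma~\ref{first}. The limit $\cR_\infty$ is therefore a complete Noetherian local ring, and it carries a universal pseudo-deformation. The same construction on $\G_S$ gives a ring $\cR$, and pull-back along $\lim$ gives a surjection $\cR_\infty\to\cR$.

\section{Tangent cones}

We assume in this section that $\beta,\gamma\geqslant1$. We will see in \S\ref{s:hida} that this follows from $f\in\cE$.

\subsection{A consequence of the Baker--Brumer theorem}
For $J\subset\Sigma_0$ put $d_J=\sum_{v\in J}d_v$.

\begin{lemma}\label{BB}
If $J\neq\varnothing$, the restriction $C\to\bigoplus_{v\in J}V_v$ has rank at least $\min(\gamma,d_J+1)$. The same holds with $B,\beta$ in place of $C,\gamma$.
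\end{lemma}

\begin{proof}
By \eqref{cft}, restriction to the inertia groups at $J$ has rank $d_J$. If $d_J<\gamma$, choose $v\in J$ and $w\in\Sigma_p\setminus(J\cup\Sigma_1)$. It suffices to find a class unramified outside $w$ and non-zero at $v$, since such a class lies in $C$.

Let $\iota:H\to\bar\Q_p$ induce a place above $w$. By class field theory there is a class $\eta$ with coefficients in $\bar\Q_p$, unramified outside $w$, which on the local units of $H$ above $w$ is given by
\[
\lambda(y)=\sum_{g\in\Gal(H/F)}\phi(g)\log_p\iota(gy).
\]
Let $y\in H^\times$ generate a positive power of a prime above $v$. By reciprocity, the value of $\eta$ on the Frobenius at this prime is a non-zero multiple of $\lambda(y)$. As $v$ splits completely in $H$, the $\iota(gy)$ are multiplicatively independent, and they are $p$-adic units. Their logarithms are thus linearly independent over $\Q$, hence over $\bar\Q$ by \cite{Bru}. So $\lambda(y)\neq0$.
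\end{proof}

For $v\in\Sigma_0$, let $B_v^*\subset B^*$ and $C_v^*\subset C^*$ be the images of $V_v^*$. By the lemma,
\begin{equation}\label{dims}
\dim B_v^*=\min(\beta,d_v+1),\qquad\dim C_v^*=\min(\gamma,d_v+1).
\end{equation}

\subsection{A determinantal model}
Consider the vector space $B\oplus C\oplus\bigoplus_{v\in\Sigma_0}V_v^2$, whose points we write as $(b,c,(\alpha_v,\delta_v)_v)$. After choosing a basis of $V_v$ we view
\[
Y_v=\begin{pmatrix}\alpha_v&b_v\\c_v&\delta_v\end{pmatrix}
\]
as a matrix of size $2\times(2d_v+2)$. Let $A$ be the ring of polynomial functions on this space, modulo the $2\times2$ minors of all the $Y_v$. Besides the degree, $A$ has a grading by \emph{weight}, in which $B^*$ has weight $1$, $C^*$ has weight $-1$ and the other coordinates have weight $0$. A subscript $0$ on a module denotes its part of weight $0$.

Introduce variables $z_v$ of degree $0$ and weight $1$, and define
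\[
\mu:A\to k[B\oplus C][z_v^{\pm1}:v\in\Sigma_0],\qquad\alpha_v\mapsto z_vc_v,\quad\delta_v\mapsto z_v^{-1}b_v.
\]
Our model is the graded domain $\cG=\mu(A_0)$. It is generated by the products $B^*C^*$ and the spaces $z_vC_v^*$ and $z_v^{-1}B_v^*$.

If $\Sigma_\phi=\varnothing$, then by \eqref{cft} the space $C$ is the kernel of a surjection $\sum\ell_v:\bigoplus_{v\in\Sigma_0}V_v\to k^r$ which is bijective on unramified classes. In this case we put
\[
\Delta_C=\det(\ell_v(\alpha_v))_{v\in\Sigma_0}\in A_0.
\]
If $\Sigma_1=\varnothing$ we define $\Delta_B$ in the same way, from $B$ and the $\delta_v$. This gives $\nu$ elements of degree $r$.

\begin{lemma}\label{det}
Let $T$ be a ring. For $v\in\Sigma_0$ let $\ell_v:T^{d_v+1}\to T^r$ be linear and let $\alpha_v,c_v\in T^{d_v+1}$. Suppose that $\alpha_v\wedge c_v=0$ for all $v$, and that $\sum_v\ell_v(c_v)=0$. If $t\in T$ satisfies $t\alpha_v\in Tc_v$ for some $v$, then $t\det(\ell_w(\alpha_w))_w=0$. This applies in particular when $t$ is a coordinate of $c_v$.
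\end{lemma}

\begin{proof}
The product is a multiple of the determinant obtained by putting $\ell_v(c_v)=-\sum_{w\ne v}\ell_w(c_w)$ in column $v$. The latter vanishes because $\ell_w(c_w)\wedge\ell_w(\alpha_w)=0$.
\end{proof}

\begin{prop}\label{model}
\begin{enumerate}
\item The ring $\cG$ is Cohen--Macaulay of dimension $\beta+\gamma+r-1$.
\item The kernel of $A_0\to\cG$ is generated by those of $\Delta_B,\Delta_C$ which are defined.
\item Up to a shift of degree, the canonical module of $\cG$ is the $\cG$-module $\Omega$ generated by the elements
\[
\varphi\cdot\prod_vz_v^{i_v}\quad\text{of weight }\gamma-\beta,\qquad\varphi\in k[B\oplus C],\quad|i_v|\leqslant d_v.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: local resolutions.} Let $D_v$ be the coordinate ring of the variety of all $2\times(2d_v+2)$ matrices of rank at most $1$. Taking traceless parts makes it an algebra over $P_v=k[V_v\otimes\mathfrak{sl}_2]$. Let $Z$ be the vector bundle over $\PP^1$ whose fibre at a line $L\subset k^2$ is $V_v\otimes\Hom(k^2,L)$. Then $\rH^0(Z,\cO_Z)=D_v$ and $\rH^1(Z,\cO_Z)=0$. Moreover $Z$ is a subbundle of the trivial bundle $V_v\otimes\mathfrak{sl}_2$, with quotient $V_v\otimes\cO(2)$. Pushing forward its Koszul complex \cite[Theorems~5.1.2 and 5.4.1]{Wey} gives an $\SL_2$-equivariant free resolution of $D_v$ over $P_v$. Its $j$-th term is
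\begin{equation}\label{res}
\textstyle\bigwedge^{j+1}V_v^*\otimes\Sym^{2j}(k^2)\otimes P_v(-j-1)\qquad(0\leqslant j\leqslant d_v),
\end{equation}
with an additional summand $P_v$ for $j=0$. The weights of $\Sym^{2j}(k^2)$ are $-j,\dots,j$.

Put $a_v=\alpha_v-\delta_v$, and let $P=k[a,b,c]$ be the ring of polynomials on $\bigoplus_{v\in\Sigma_0}V_v\oplus B\oplus C$. It has dimension $\beta+\gamma+r+d_0$, and $A$ is finite over it. Let $\mathbb F$ be the tensor product of the resolutions \eqref{res}, base changed to $P$. It is a free complex of length $d_0$ with $\rH_0(\mathbb F)=A$. It is exact outside the support of $A$, since there one of the factors is split exact.

\emph{Step 2: components.} At each point of $\Spec A$ the columns of $Y_v$ lie on some line $L_v$. Let $J$, resp.\ $J'$, be the set of $v$ for which $L_v$ is the first, resp.\ second, coordinate axis. For $v\in J$ the conditions are $c_v=\delta_v=0$, with $\alpha_v$ free. For $v\in J'$ they are $b_v=\alpha_v=0$, with $\delta_v$ free. For the other $v$ they are $\alpha_v=z_vc_v$ and $\delta_v=z_v^{-1}b_v$, for some $z_v\ne0$. The points of type $(J,J')$ are thus parametrised by an irreducible variety of dimension
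\[
\beta+\gamma+r-\Big(\rk\big(C\to\textstyle\bigoplus_JV_v\big)-d_J\Big)-\Big(\rk\big(B\to\bigoplus_{J'}V_v\big)-d_{J'}\Big).
\]
By Lemma~\ref{BB} this is at most $\beta+\gamma+r$. Equality requires either $J=J'=\varnothing$, or that $b$ or $c$ vanish identically on the variety.

So the support of $A$ has codimension at least $d_0$ in $\Spec P$. By the acyclicity lemma, a free complex of length $d_0$ which is exact at all primes of depth less than $d_0$ is acyclic \cite[\S1.4]{BH}. Hence $\mathbb F$ resolves $A$, and $A$ is Cohen--Macaulay of pure dimension $\beta+\gamma+r$.

Let $\gb$ and $\gc$ be the ideals generated by $B^*$ and $C^*$. The count above shows that every minimal prime of $A$ other than $\ker\mu$ contains $\gb\gc$. On the open set where all $\alpha_v$ and $c_v$ are non-zero, the minors say that the first row of $Y_v$ is a unique unit multiple of the second. So $\mu$ is an isomorphism there, and $A$ is reduced at $\ker\mu$. It follows that $\ker\mu=\rH^0_{\gb\gc}(A)$. Writing $\cI=(\gb\gc)_0$, we get $\cG=A_0/\rH^0_\cI(A_0)$.

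\emph{Step 3: local cohomology.} The complex $R\Gamma_\gc(A)$ is $\rH^\gamma_\gc(P)\otimes_P\mathbb F[-\gamma]$. The weights of $\rH^\gamma_\gc(P)$ are at least $\gamma$, and its part of weight $\gamma$ is free over $k[a]$ on one generator of degree $-\gamma$. The generators of $\mathbb F_j$ have weights at least $-j\geqslant-d_0\geqslant-\gamma$. Exactly one generator has weight $-d_0$; it lies in $\mathbb F_{d_0}$ and has degree $d_0+r$. Therefore $R\Gamma_\gc(A)_0$ is concentrated in cohomological degree $0$, and
\[
\rH^0_\gc(A)_0\simeq\begin{cases}k[a](-r)&\text{if }\Sigma_\phi=\varnothing,\\0&\text{otherwise.}\end{cases}
\]
The same holds for $\gb$ and $\Sigma_1$. Put $N=\rH^0_\gb(A)_0\oplus\rH^0_\gc(A)_0$. In weight $0$ the Mayer--Vietoris triangle reads
\[
R\Gamma_{\gb+\gc}(A)_0\to N\to R\Gamma_\cI(A_0).
\]
The resolution $\mathbb F$ shows that the first term has no cohomology in degrees less than $\beta+\gamma-d_0=d$. As $d\geqslant2$, we get $N=\rH^0_\cI(A_0)$. The cone of the second map is then $R\Gamma_\cI(\cG)$, so $R\Gamma_\cI(\cG)\simeq R\Gamma_{\gb+\gc}(A)_0[1]$. Taking local cohomology along the variables $a$, we obtain at the irrelevant maximal ideals
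\[
\rH^i_{\cG_+}(\cG)\simeq\rH^{i+1}_{A_+}(A)_0\qquad\text{for all }i.
\]
This proves (i). By graded local duality it also gives $\omega_\cG\simeq(\omega_A)_0$.

\emph{Step 4: the kernel.} Suppose that $\Sigma_\phi=\varnothing$. By Lemma~\ref{det}, $\Delta_C$ lies in $\rH^0_\gc(A)_0$. It does not vanish at a point where $b,c$ and the $\delta_v$ are zero and each $\alpha_v$ is unramified and non-zero. Having degree $r$, it generates $\rH^0_\gc(A)_0$. The same applies to $\Delta_B$, and (ii) follows.

\emph{Step 5: the canonical module.} The ring $D_v$ is the Segre product of polynomial rings in $2$ and in $2d_v+2$ variables. Its canonical module is the Segre product of theirs \cite[Theorem~4.3.1]{GW}, namely
\[
\omega_{D_v}=\bigoplus_{j\geqslant0}\Sym^{j+2d_v}(k^2)\otimes\Sym^j(k^{2d_v+2})\simeq\sum_{|i|\leqslant d_v}D_vz_v^i.
\]
This isomorphism preserves weights, because the generators span a representation of $\SL_2$. The generator of $\omega_{P_v}$ has weight $0$ and that of $\omega_P$ has weight $\beta-\gamma$. Dualising $\mathbb F$ thus shows that $\omega_A$ is the base change to $A$ of $\bigotimes_v\omega_{D_v}$, with weights raised by $\beta-\gamma$. So $\mu$ induces a surjection $\omega_\cG=(\omega_A)_0\to\Omega$. The source is torsion-free of rank one and the target is torsion-free and non-zero, so this is an isomorphism.
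\end{proof}

\begin{prop}\label{gor}
The ring $\cG$ is Gorenstein exactly in cases {\rm(a)}, {\rm(b)}, {\rm(c)} of Theorem~\ref{A}. In cases {\rm(a)} and {\rm(b)} it is a polynomial ring. If the coefficient in Theorem~\ref{A}{\rm(iii)} is non-zero, it is the dimension of the lowest graded piece of $\omega_\cG$.
\end{prop}

\begin{proof}
The last assertion is clear from Proposition~\ref{model}(iii). By symmetry assume that $m=\beta-\gamma=d_1-d_\phi\geqslant0$. By \eqref{dims} the three cases become
\begin{itemize}
\item[(a)] $\gamma=1$;
\item[(b)] $\Sigma_0=\{v\}$ and $B_v^*=B^*$, hence also $C_v^*=C^*$;
\item[(c)] $m=d_0$ and $C_v^*=C^*$ for all $v\in\Sigma_0$.
\end{itemize}
In case (b), $\cG$ is generated by $z_vC^*$ and $z_v^{-1}B^*$. In case (a) it is generated by $B^*C^*$ if $r=0$. If $r=1$ it is generated by $z_vC^*$, $z_v^{-1}B_v^*$ and $B'C^*$, where $B'$ is a complement of $B_v^*$. Each time there are $\dim\cG$ generators, so $\cG$ is a polynomial ring.

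In case (c), put $\omega=\prod z_v^{-d_v}\in\Omega$. Each monomial generator of $\Omega$, divided by $\omega$, has weight $0$ and non-negative exponents in the $z_v$. It is therefore a product of elements of $B^*C^*$ and of the $z_vC^*$. So $\Omega=\cG\omega$.

Conversely, suppose that $\Omega$ is cyclic. Its lowest graded piece is then a line, and generates it. Recall that $\cG$ is $\bigoplus_v(z_vC_v^*\oplus z_v^{-1}B_v^*)$ in degree $1$.

If $m>d_0$, the lowest piece is $\Sym^{m-d_0}(C^*)\prod z_v^{-d_v}$, so $\gamma=1$.

If $m=d_0$, it is spanned by $\omega$. As $z_vC^*\omega\subset\Omega$, we get $C_v^*=C^*$ for all $v\in\Sigma_0$.

If $m<d_0$, it is spanned by the $\prod z_v^{i_v}$ with $|i_v|\leqslant d_v$ and $\sum i_v=-m$. There are at least two of these unless $r=1$. So $\Sigma_0=\{v\}$ and $\Omega=\cG z_v^{-m}$. As $z_v^{-m-1}B^*\subset\Omega$, we get $B_v^*=B^*$.
\end{proof}

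\subsection{An upper bound for the deformation rings}
Let $A_0'$ and $\cG'$ be obtained from $A_0$ and $\cG$ by adjoining, in degree $1$, a variable $X$ and coordinates on the $V_v$ for $v\in\Sigma_p\setminus\Sigma_0$. Then
\begin{equation}\label{dimG}
\dim\cG'=2d+\#\Sigma_p.
\end{equation}
Given a pseudo-deformation to $T$, put $\Fil^nT=\sum_{i+2j\geqslant n}\gm^iI^j$. This filtration defines the $\gm$-adic topology.

\begin{prop}\label{bound}
Let $T$ be generated by a pseudo-deformation on $\Gamma$.
\begin{enumerate}
\item There is a natural graded surjection $A_0'\to\gr T$. Moreover $\dim T/I<\dim\cG'$.
\item If $\Sigma_\phi=\varnothing$, the image of $\Delta_C$ lifts to a determinant $\tilde\Delta_C\in\Fil^rT$ which annihilates $I$ and the values of all the $\delta_v$. If $\Sigma_1=\varnothing$, the same holds for $\Delta_B$ and the $\alpha_v$.
\end{enumerate}
Consequently $\cG'$ surjects onto $\gr(T/(\tilde\Delta))$, where $(\tilde\Delta)$ is the ideal generated by these $\nu$ lifts.
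\end{prop}

\begin{proof}
(i) The ring $\gr T$ is generated by $\gr^1T=\gm/(\gm^2+I)$ and by the image of $I/\gm I$ in $\gr^2T$. Lemma~\ref{first} gives a linear map from the variables of weight $0$ onto the former, and a linear map from $B^*\otimes C^*$ onto the latter. The relations of $A_0'$ are the Segre relations on $B^*\otimes C^*$, the minors of weight $0$, the minors of weight $-1$ multiplied by $B^*$, and the minors of weight $1$ multiplied by $C^*$. They hold in $\gr T$ by \eqref{segre} and the three identities \eqref{ord}.

Applying this to $T/I$ shows that $\gr(T/I)$ is a quotient of $A_0'/\cI A_0'$. The latter is finite over a polynomial ring in $1+\sum_{v\mid p}(d_v+1)=1+d+\#\Sigma_p$ variables. Now use \eqref{dimG} and $d\geqslant2$.

(ii) For $v\in\Sigma_0$ choose $h_{v,0},\dots,h_{v,d_v}\in\G_v$ giving a basis of $V_v^*$. Choose a finite set $\Xi\subset\Gamma$ such that the $\sx(g,h)$ with $g\in\Xi$ generate $I$, and such that for each $v\in\Sigma_0$ the ideal generated by $\delta_v(\G_v)$ is generated by values at elements of $\Xi$. Let $\mathcal C\subset T^\Xi$ be the submodule generated by the vectors $\mathsf c(h)=(\sx(g,h))_{g\in\Xi}$.

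As in Lemma~\ref{first}(i), the function $\phi^{-1}\mathsf c\bmod\gm\mathcal C$ belongs to $C\otimes\mathcal C/\gm\mathcal C$. Since $C$ embeds in $\bigoplus_{v\in\Sigma_0}V_v$, Nakayama's lemma shows that the $\mathsf c(h_{v,i})$ generate $\mathcal C$. Since $\sum\ell_v$ kills $C$, we have $\sum_v\ell_v\big((\mathsf c(h_{v,i}))_i\big)\in(\gm\mathcal C)^r$. So there are $T$-linear maps $\tilde\ell_v\equiv\ell_v\pmod\gm$ with
\[
\sum_v\tilde\ell_v\big((\sx(g,h_{v,i}))_i\big)=0\qquad\text{for all }g\in\Xi.
\]
Put $\tilde\Delta_C=\det\big(\tilde\ell_v((\alpha_v(h_{v,i}))_i)\big)_v$. For each $g\in\Xi$ apply Lemma~\ref{det} with $c_v=(\sx(g,h_{v,i}))_i$. By \eqref{ord}, $\tilde\Delta_C$ kills the $\sx(g,h_{v,i})$, and it kills $\delta_v(g)$ when $g\in\G_v$. Finally, $\delta_v$ takes values in $I$ for $v\in\Sigma_1$.
\end{proof}

\section{Hida families through \texorpdfstring{$f$}{f}}

\subsection{The nearly ordinary Hecke algebra}\label{s:hida}
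Call $\kappa:\bL\to\bar\Q_p$ a \emph{weight two point} if $\kappa\circ(\Phi\varepsilon^{-1})$ and the $\kappa\circ\Theta_v$ have finite order. Such points are Zariski dense, also in the line $X_1=\dots=X_d=0$.

Let $\pi$ be a cuspidal Hilbert automorphic representation of parallel weight two. Its Galois representation $\rho_\pi$ is irreducible, and is compatible with the local Langlands correspondence away from $p$ \cite{Car,Tay}. We normalise it so that arithmetic Frobenius at a good prime $\gl$ has trace $T_\gl$. If $\pi$ is nearly ordinary, then for $v\mid p$ the nearly ordinary part of $\pi_v$ is a line. The Hecke operator of $\mathrm{diag}(y,1)$ acts on this line by $\chi_v(y)$, where $\chi_v$ is a quotient of $\rho_{\pi|\G_v}$ \cite{Wiles,HidaGal}. We write $U_v$ for this operator when $y$ is a fixed uniformiser.

Consider the nearly ordinary $\pi$ of tame conductor dividing $\gn$ for which $(\det\rho_\pi,\chi_{v|\rI_v})=\kappa\circ(\Phi,\Theta_v)$ for a weight two point $\kappa$. Let $\bT\subset\prod_\pi\bar\Q_p$ be the $\bL$-algebra generated by the $T_\gl$ for $\gl\nmid\gn p$ and the $U_v$. This is Hida's reduced nearly ordinary Hecke algebra. It is finite and torsion-free over $\bL$, and it interpolates all cohomological weights \cite{HidaNO}. Its generic fibre is the part of $\cE$ above the component of the weight space under consideration. The point $f$ is given by $T_\gl\mapsto1+\phi(\gl)$ and $\chi_v\mapsto\theta_v$, and $\cT$ is the completion of $\bT_f$.

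By Chebotarev's theorem the traces of the $\rho_\pi$ define a continuous function $t:\G_S\to\bT$. The functions $\sa,\sd,\sx$ are polynomials over $\Z[1/2]$ in translates of $t$. They define a pseudo-deformation to $\cT$, and so a surjection $\cR\to\cT$. As the $\rho_\pi$ are irreducible, $I$ contains a non-zero divisor of $\bT_f$, hence of $\cT$. In particular $\beta,\gamma\geqslant1$, by Lemma~\ref{first}(i).

\subsection{Quaternionic modules}
Let $q\in\{0,1\}$ be the parity of $d$. Let $D$ be a quaternion algebra over $F$ split at all finite places and at exactly $q$ real places. It is a division algebra. Let $\mathfrak H$ be a point if $q=0$. If $q=1$, let $\mathfrak H=\mathbb C\setminus\mathbb R$ and let $w_\infty$ be its complex conjugation.

Let $(Q,\Pi)$ be $(Q_n,\Pi_n)$ or $(\varnothing,1)$, and let $\Theta_\gq:\go_\gq^\times\to\Pi$ be the natural map for $\gq\in Q$. Let $K_m\subset K_0(\gn\gl_0Qp^m)$ be the subgroup whose diagonal entries are congruent modulo $\gl_0$. The group $D^\times/F^\times$ acts freely on $\mathfrak H\times\GL_2(\A_F^\infty)/K_m\A_F^{\infty,\times}$. Indeed, stabilisers are finite, and the ratio of the eigenvalues of a stabilising element is a root of unity congruent to $1$ modulo a prime above $\gl_0$, hence equal to $1$. The quotient $\mathcal Y_m$ is a finite set or a compact Riemann surface.

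Let $\Psi$ be equal to $\Phi\varepsilon^{-1}$ on the centre, and for $g\in K_m$ put
\[
\Psi(g)=\prod_{w\mid\gn Qp}\Phi\varepsilon^{-1}(g_{w,22})\prod_{w\mid Qp}\Theta_w(g_{w,11}/g_{w,22}).
\]
Let $N$ be a $\bL[\Pi]$-module of finite length. For large $m$, $\Psi$ defines an action of $K_m\A_F^{\infty,\times}/F^\times$ on $N$, hence a local system on $\mathcal Y_m$. The ordinary part $\rH^i(\mathcal Y_m,N)^{\ord}$ for $\prod U_v$ is independent of $m$, by Hida's contraction argument.

This ordinary part vanishes for $i\neq q$. Indeed, if $q=1$, strong approximation shows that a global section is invariant under $\SL_2(\A_F^\infty)$. So $U_v$ acts on $\rH^0$ as $\mathrm Nv$ times a translation, and is nilpotent. Poincar\'e duality gives the same for $\rH^2$. The functor $N\mapsto\rH^q(\mathcal Y_m,N)^{\ord}$ is therefore exact, and equals $M_Q\otimes N$ for a \emph{finite free} $\bL[\Pi]$-module $M_Q$.

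By the Jacquet--Langlands correspondence, the specialisation of $M_Q$ at a weight two point and a character of $\Pi$ is the sum, over cuspidal $\pi$ of weight two, of the spaces of nearly ordinary vectors in $\pi^\infty$ transforming by $\Psi$. Each occurs $2^q$ times, once for each sign of $w_\infty$ when $q=1$. Let $\bT_Q\subset\End(M_Q)$ be the $\bL[\Pi]$-algebra generated by the $T_\gl$ for $\gl\notin S\cup Q$ and the $U_v$. It embeds in $\prod_\pi\bar\Q_p$, so it is reduced and carries continuous functions $t$ and $\chi_v$ as above. There are surjections $\bT_Q\to\bT_\varnothing\to\bT$.

Let $w\in Q\cup\{\gl_0\}$ and let $\sigma\in\G_w$ be a Frobenius lift. Write $U_\sigma$ for the Hecke operator of $\mathrm{diag}(y,1)$, where $y$ is the uniformiser corresponding to $\sigma$. Local--global compatibility gives, on each specialisation and hence on $M_Q$,
\begin{equation}\label{hecke}
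U_\sigma^2-t(\sigma)U_\sigma+\Phi(\sigma)=0.
\end{equation}
Let $\tilde\bT_Q$ be obtained from $\bT_Q$ by formally adjoining a root $U_{\gl_0}$ of \eqref{hecke} at $\gl_0$ and, if $q=1$, an involution $w_\infty$. It acts on $M_Q$. Let $\tilde f$ be the point of $\tilde\bT_\varnothing$ above $f$ at which $U_{\gl_0}=w_\infty=1$. Since $\phi(\gl_0)\ne1$, the ring $\tilde\bT_\varnothing$ is \'etale over $\bT_\varnothing$ at $\tilde f$.

\begin{lemma}\label{mult}
The completed local ring of $\tilde\bT_\varnothing$ at $\tilde f$ is $\cT$. The completion $M$ of $M_\varnothing$ at $\tilde f$ is a faithful $\cT$-module with $\rk_\varLambda M=\rk_\varLambda\cT$. There is a Zariski neighbourhood $\cU$ of $\tilde f$ which is \'etale over $\bL$ at all of its points above weight two points.
\end{lemma}

\begin{proof}
Let $\gl\mid\gn\gl_0$. There are finitely many inertial types at $\gl$ of bounded conductor. So $t_{|\rI_\gl}=1+\phi$ on some neighbourhood $\cU$ of $\tilde f$ in $\Spec\tilde\bT_\varnothing[1/p]$. If $\pi_\gl$ is special, then $\mathrm N\gl\cdot t(\sigma)^2=(1+\mathrm N\gl)^2\Phi(\sigma)$ at $\pi$ for a Frobenius lift $\sigma$. This equation fails at $f$. Shrink $\cU$ so that it fails everywhere, and so that $\cU$ is \'etale over $\bT_\varnothing$, hence reduced.

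The points of $\cU$ above weight two points are dense, and each comes from some $\pi$. By the above, $\rho_{\pi|\rI_\gl}=\mathbf1\oplus\phi$ for all $\gl\mid\gn\gl_0$, so $\pi$ has tame conductor exactly $\gn$. Hence the kernel of $\bT_\varnothing\to\bT$ vanishes on $\cU$, which gives the first claim.

By strong multiplicity one and the theory of newforms, the generalised eigenspace of such a point in the specialisation of $M_\varnothing$ is a line. So $M_\varnothing$ has full support on $\cU$, and is free of rank one at these points. The fibre of $\cU$ over $\bL$ is therefore reduced at them. The other claims follow.
\end{proof}

\section{Patching and modularity}

In this section we assume \eqref{TW}.

\subsection{The patched module}
Let $\bS=\bL[[y_1,\dots,y_s]]$. Map it onto $\bL[\Pi_n]$ by sending $1+y_j$ to a generator of the $j$-th factor. Let $\ga=(y_1,\dots,y_s)$, and let $\gp=\ker(\bS\to\cO)$ be the augmentation ideal. The completion of $\bS_\gp$ is $\cS=\varLambda[[y_1,\dots,y_s]]$. By \eqref{dimG},
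\begin{equation}\label{numerology}
\dim\cS=d+1+s=\dim\cG'.
\end{equation}
Write $U_j=U_{\sigma_{j,n}}$. There is a second Frobenius lift $\sigma'_{j,n}$ at $\gq_{j,n}$ whose operator is $(1+y_j)U_j$. The elements $\tilde\sigma_j=(\sigma_{j,n})_n$ and $\tilde\sigma_j'=(\sigma'_{j,n})_n$ of $\Gamma$ both have limit $\sigma_j$.

\begin{prop}\label{patch}
There is a finite free $\cS$-module $M_\infty$ with an $\cS$-linear action of $\cR_\infty$, such that $M_\infty/\ga\simeq M$ as $\cR_\infty$-modules. The image $\cT_\infty$ of $\cR_\infty$ in $\End_\cS(M_\infty)$ contains $\cS$. Each $y_j$ is the image of an element of $\ker(\cR_\infty\to\cR)$.
\end{prop}

\begin{proof}
\emph{Construction.} For each $i$, the ultraproduct of the modules $M_{Q_n}/\gm_\bS^i$ is flat over the finite ring $\bS/\gm_\bS^i$. Let $\cM$ be the inverse limit of these ultraproducts. It is flat over $\bS$, and its formation commutes with quotients by ideals of $\bS$ \cite[Tag~0912]{Stacks}. The ring
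\[
\mathbb H=\Big(\prod_n\tilde\bT_{Q_n}\Big)[U_1,\dots,U_s]
\]
acts on $\cM$, and a sequence of elements of $\bL$ acts as its limit. Let $\gP$ be the kernel of the map $\mathbb H\to\cO$ which takes limits in $\tilde\bT_\varnothing$, evaluates at $\tilde f$ and sends each $U_j$ to $1$.

\emph{Old forms.} The module $M_{Q_n}/\ga$ has level $K_0(\gq)$ at each $\gq\in Q_n$. Let $w$ be the operator $\left(\begin{smallmatrix}0&1\\\varpi_\gq&0\end{smallmatrix}\right)$, whose square is the central operator $S_\gq$. Let $\mathrm{tr}$ be the trace to level prime to $\gq$. One has $\mathrm{tr}\circ w=w+U_\gq$. So $U_\gq=-w$ modulo old forms, and $U_\gq^2-S_\gq$ maps everything into old forms. The composite of $(m,m')\mapsto m+wm'$ with $(\mathrm{tr},\mathrm{tr}\circ w)$ has determinant $(1+\mathrm N\gq)^2S_\gq-T_\gq^2$.

Apply this to the primes of $Q_n$ one at a time, and pass to the limit, using the compactness of $M_\varnothing$. We obtain an $\mathbb H$-linear map
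\[
M^{\rm old}=M_\varnothing[U_1,\dots,U_s]\big/\big(U_j^2-t(\sigma_j)U_j+\Phi(\sigma_j)\big)_j\longrightarrow\cM/\ga.
\]
Its cokernel is killed by $u=\prod_j(U_j^2-\Phi(\sigma_j))$, and its kernel by $\prod_j(t(\sigma_j)^2-4\Phi(\sigma_j))$. At $\gP$ these take the non-zero values $\prod(1-\phi(\sigma_j))$ and $\prod(1-\phi(\sigma_j))^2$. Hence $\cM_\gP/\ga\simeq M^{\rm old}_\gP$. By Hensel's lemma the completion of this module is $M$.

It follows that $\cM_\gP/\gp^i$ is finite and flat over $\bS_\gp/\gp^i$. So $M_\infty=\varprojlim_i\cM_\gP/\gp^i$ is finite free over $\cS$, and $M_\infty/\ga=M$. The $\cS$-algebra $\mathcal H\subset\End_\cS(M_\infty)$ generated by $\mathbb H$ is finite and local with residue field $k$. The functions $\sa,\sd,\sx,\chi_v$ on the $\bT_{Q_n}[1/2]$ define $\mathcal H$-valued functions on $\Gamma$ and $\G_v$. These satisfy all the identities of \S\ref{s:pseudo}, and induce on $M$ the pseudo-deformation to $\cT$.

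\emph{Admissibility.} By the Artin--Rees lemma it suffices to check admissibility in each $\End(\cM_\gP/\gp^i)$. The operator $u$ has finite rank on $(\cM/\gp)[1/p]$. Hence $V=u^i(\cM/\gp^i)[1/p]$ is a finite dimensional $\mathbb H$-module, and it has $\cM_\gP/\gp^i$ as a direct summand. The module $\cM/\gp^i$ is $\cO$-flat and $p$-adically separated. So $L=V\cap\cM/\gp^i$ is a lattice in $V$, and the finite module $L/p^m$ embeds in the ultraproduct of the $M_{Q_n}/(\gp^i,p^m)$. Choosing representatives embeds it in almost all of these modules. The image is $\bT_{Q_n}$-stable for almost all $n$, since $L/p^m$ is stable under the product of these rings.

Now let $h_n:\G_{S\cup Q_n}\to\bT_{Q_n}$ be continuous functions. For every $g\in\Gamma$, the sequence $(h_n(g_n))_n$ acts on $L/p^m$ as almost all of its terms do. This is admissibility, and it applies to $2\sa$, $2\sd$ and $4\sx$. Likewise $\chi_v$ acts continuously on $L/p^m$, because $\G_v$ has only finitely many continuous homomorphisms to a given finite group. We thus obtain a map $\cR_\infty\to\mathcal H$.

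\emph{The variables $y_j$.} For $g=\tilde\sigma_j$ or $\tilde\sigma_j'$, the polynomial $Z^2-(\sa+\sd)(g)Z+\Phi(g)$ has a unique root in $\cR_\infty$ congruent to $1$. By \eqref{hecke} these two roots map to $U_j$ and $(1+y_j)U_j$. Their quotient therefore maps to $1+y_j$ in $\mathcal H$, whereas it maps to $1$ in $\cR$.
\end{proof}

\subsection{The \texorpdfstring{$R=T$}{R=T} theorem}

\begin{thm}\label{main}
One has $\cR_\infty/(\tilde\Delta)\xrightarrow{\sim}\cT_\infty$ and $\cG'\xrightarrow{\sim}\gr\cT_\infty$. The ring $\cT_\infty$ is finite free over $\cS$, and $\cT_\infty/\ga\xrightarrow{\sim}\cT$.
\end{thm}

\begin{proof}
The ring $\cT_\infty$ is finite and torsion-free over $\cS$, so all its associated primes have dimension $\dim\cS$. By Proposition~\ref{bound}(i) and \eqref{numerology}, none of them contains $I$. Hence $(\tilde\Delta)\subset\Ann(I)$ maps to zero in $\cT_\infty$, and we get surjections
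\[
\cG'\to\gr(\cR_\infty/(\tilde\Delta))\to\gr\cT_\infty.
\]
The first ring is a domain of the same dimension as the last. So both maps are isomorphisms, which proves the first sentence.

By Proposition~\ref{model}, $\gr\cT_\infty$ is a Cohen--Macaulay domain. Hence so is $\cT_\infty$, which is therefore free over $\cS$. Being a domain which acts faithfully on $M_\infty$, it satisfies
\[
\rk_\cS\cT_\infty\leqslant\rk_\cS M_\infty=\rk_\varLambda M=\rk_\varLambda\cT
\]
by Lemma~\ref{mult}. Its action on $M$ gives a surjection $\cT_\infty/\ga\to\cT$. The source is free over $\varLambda$ of rank at most $\rk_\varLambda\cT$, so this map is bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
(i) By Theorem~\ref{main} and the last assertion of Proposition~\ref{patch}, the isomorphism $\cT_\infty/\ga\to\cT$ factors through a surjection onto $\cR/(\tilde\Delta)$. So the kernel of $\cR\to\cT$ is $(\tilde\Delta)\subset\Ann(I)$. This kernel contains $\Ann(I)$, because $I$ contains a non-zero divisor of $\cT$.

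(ii) We use Theorem~\ref{A}(i), which is deduced from Theorem~\ref{main} in \S\ref{s:gor}. There are $\nu$ Eisenstein families through $f$. They give the pseudo-deformations to $k[[X]]$ with $\sx=0$, $\chi_v=\mathbf1$ and $(\sa,\sd)=(\Phi,\mathbf1)$, or, if $\Sigma_1=\varnothing$, $(\sa,\sd)=(\phi,\phi^{-1}\Phi)$. The local ring of the full eigencurve is the image of $\cR^{\ord}$ in $\cT_\cusp\times k[[X]]^\nu$. It is free over $k[[X]]$ of rank $\rk_\varLambda\cT+\nu$.

In the quotient of $\cR^{\ord}$ by $I$ and the values of the $\delta_v$, the function $\sd$ is a deformation of the trivial character unramified at $p$. It is thus trivial, and this quotient is $k[[X]]$. By Proposition~\ref{bound}(ii), the ideal of $\cR^{\ord}$ generated by $\tilde\Delta_C$ is a cyclic module over this quotient. The same argument applies to $\tilde\Delta_B$. By (i), the kernel $N$ of $\cR^{\ord}\to\cT_\cusp$ is thus generated over $k[[X]]$ by $\nu$ elements, and $\gm N=XN$.

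A comparison of ranks now gives the isomorphism, and shows that $N$ is free of rank $\nu$. As $\cT_\cusp$ is flat over $k[[X]]$, the space $N/XN$ embeds in the socle of $\cR^{\ord}/X$. If $\Sigma_0=\Sigma_p$ it has dimension $2$.
\end{proof}

\section{Local structure of the eigenvariety at \texorpdfstring{$f$}{f}}

\subsection{The Gorenstein property}\label{s:gor}

\begin{proof}[Proof of Theorem~\ref{A}]
(i) By Theorem~\ref{main}, $\cT$ is free over $\varLambda$, hence Cohen--Macaulay. So the curve $X_1=\dots=X_d=0$ in $\Spec\tilde\bT_\varnothing[1/p]$ is flat at $\tilde f$ over the line of parallel weights. Each of its components through $\tilde f$ contains infinitely many points above weight two points, and all but finitely many of these lie in $\cU$. By Lemma~\ref{mult} the curve is generically reduced near $\tilde f$. Being Cohen--Macaulay at $\tilde f$, it is reduced there. By excellence, so is its completion $\cT_\cusp$.

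(ii) and (iii) The rings $\cT$ and $\cT_\cusp$ are quotients of $\cT_\infty$ by regular sequences, so all three have the same type. In cases (a) and (b), $\cG'$ is a polynomial ring, so $\cT_\infty$ is regular and its two quotients are complete intersections.

In general, choose a homogeneous system of parameters $\vartheta$ of $\cG'$ and a homogeneous basis of $\cG'$ over $k[\vartheta]$. Lifting them makes $\cT_\infty$ a filtered free module over $k[[\vartheta]]$. So its canonical module $\omega=\Hom_{k[[\vartheta]]}(\cT_\infty,k[[\vartheta]])$ has a complete separated filtration with $\gr\omega\simeq\omega_{\cG'}$.

The lowest graded piece is a quotient of $\omega/\gm\omega$. With Proposition~\ref{gor} this gives (iii). If $\gr\omega$ is cyclic, so is $\omega$. Conversely, suppose that $\omega=\cT_\infty w$. Since $\gr\omega$ is torsion-free over $\cG'$, the initial form of $xw$ is the product of the initial forms of $x$ and $w$, for every non-zero $x\in\cT_\infty$. So $\gr\omega$ is cyclic (compare \cite{Hoc}). Thus $\cT_\infty$ is Gorenstein if and only if $\cG$ is, and (ii) follows from Proposition~\ref{gor}.
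\end{proof}

\subsection{The degree of the weight map}

\begin{proof}[Proof of Theorem~\ref{C}]
Here \eqref{TW} holds, $\beta=\gamma=r=d$, and all $d_v$ equal $1$. Let $x$ record the degree and $z$ the weight, and put $E=(1-xz)(1-x/z)$. The Euler characteristic of the resolution \eqref{res} is
\[
1+2x-x^2(z+1+z^{-1})=xE+(1+x)(1-x^2).
\]
The Hilbert series of $A_0$ is therefore
\[
(1-x)^{-2d}\sum_{j=0}^d\binom djx^{d-j}(1+x)^j(1-x^2)^j\,[z^0]E^{-j}.
\]
For $j\geqslant1$, as $x\to1$ one has
\[
[z^0]E^{-j}=\sum_{i\geqslant0}\binom{i+j-1}{j-1}^2x^{2i}\sim\binom{2j-2}{j-1}(1-x^2)^{1-2j}.
\]
So the term $j=d$ dominates, and the series is asymptotic to $e_d(1-x)^{1-3d}$ with $e_d=2\binom{2d-2}{d-1}$. The kernel of $A_0\to\cG$ has dimension $2d<3d-1$. By Theorem~\ref{main} it follows that
\[
\dim_k\cT_\infty/\Fil^n\sim e_d\,n^{3d}/(3d)!.
\]
On the other hand $\gm_\cS^n\cT_\infty\subset\Fil^n$, and $\dim_k\cT_\infty/\gm_\cS^n\cT_\infty\sim\rk_\varLambda\cT\cdot n^{3d}/(3d)!$. This proves the inequality.

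Equality holds if the classes in $\gr^1\cT_\infty$ of the $3d$ variables of $\cS$ form a system of parameters of $\cG'$. Indeed $\cG'$ is then free of rank $e_d$ over the ring which they generate, and a basis lifts to an $\cS$-basis of $\cT_\infty$. So let $\lambda:\cG'\to\bar\Q_p$ be a common zero of these classes. We must show that it is the origin.

Lift $\lambda_{|\cG}$ to a point $(b,c,\alpha,\delta)$ of $\Spec A$. On $\gr^1\cT_\infty$, the map $\lambda$ factors through $\gr^1\cT$ and kills $X,X_1,\dots,X_d$. Hence $\lambda(\chi_v-1)$ is unramified, and $\lambda(\phi^{-1}\sa-1)=-\lambda(\sd-1)$ is a continuous homomorphism on $\G_S$. By Leopoldt's conjecture the latter is cyclotomic. So there are scalars $a$ and $u_v$ such that, after reordering the columns,
\[
Y_v=\begin{pmatrix}a&b_v&u_v&(L^+b)_v\\c_v&-a&(L^-c)_v&u_v\end{pmatrix},
\]
where $b_v,c_v$ now denote the coefficients of $\log_p$. The vanishing of the minors gives
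\[
b_vc_v=-a^2,\qquad c_v(L^+b)_v=au_v=-b_v(L^-c)_v,\qquad u_v^2=(L^+b)_v(L^-c)_v.
\]
Thus $(b,c)$ satisfies \eqref{system}, so $b=0$ or $c=0$. Then $a$ and the $u_v$ vanish, and $\lambda$ is the origin.
\end{proof}

\begin{rem}\label{generic}
The pairs $(b,c)\in\PP^{d-1}\times\PP^{d-1}$ with $b_vc_v$ non-zero and independent of $v$ form a variety of dimension $d-1$. Each of them imposes $d$ independent linear conditions on $(L^+,L^-)$. The pairs with disjoint supports $J,J'$ form a variety of dimension $\#J+\#J'-2$, and each imposes $\#J+\#J'$ conditions. So \eqref{system} is solvable only when $(L^+,L^-)$ lies in a proper closed subvariety defined over $\Q$. In particular it has no solution if the entries of $L^\pm$ are algebraically independent.
\end{rem}

\subsection{The case of one irregular prime}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $\Sigma_0=\{v\}$. By \eqref{dims} one has $C_v^*=C^*$, and $B_v^*$ has codimension $d_1-1$ in $B^*$. Choose $h_1,\dots,h_{d_0}\in\G_v$ giving a basis of $C^*$, and $g_2,\dots,g_{d_1}\in\G_S$ giving a basis of a complement $B'$ of $B_v^*$. In $\cT$ put
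\[
Z_{1j}=\alpha_v(h_j),\qquad Z_{ij}=\sx(g_i,h_j)\quad(i\geqslant2).
\]
The $2\times2$ minors of this matrix vanish by \eqref{segre} and \eqref{ord}.

Since $\Ann(I)=0$ in $\cT$, Proposition~\ref{bound} shows that $\gr\cT$ is a quotient of $\cG'$. The ring $\cG$ is generated by $z_vC^*$, $B'C^*$ and $z_v^{-1}B_v^*$. The first two map into the span of the classes of the $Z_{ij}$. The third maps into the span of the values of $\delta_v=\alpha_v-\xi$, and the additional variables of $\cG'$ map to $X$ and to values of $\xi$. By Leopoldt's conjecture, the values of $\xi$ in $\gr^1\cT$ are multiples of the class of one element $Y$.

So $X$, $Y$ and the $Z_{ij}$ generate $\cT$ topologically. The ring in the statement is a domain of dimension $2+(d_0+d_1-1)=\dim\cT$, so its surjection onto $\cT$ is an isomorphism.
\end{proof}

\end{document}
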